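\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ric}{{\rm Ric}}
\newcommand{\Rm}{{\rm Rm}}
\newcommand{\db}{\bar\partial}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Nodal Einstein spaces and Ricci flow]{Every nodal Einstein space is the limit of a smooth Ricci flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that every compact Einstein space of dimension at least six with ordinary double points is the limit, at infinite time, of a smooth normalized Ricci flow on a closed manifold. No symmetry, stability or curvature condition is imposed. The rate of degeneration is an eigenvalue of the Einstein operator of the singular space. In particular, every nodal Calabi--Yau hypersurface of complex dimension at least three is the limit of an immortal Ricci flow, along which the Ricci curvature is bounded, Perelman's $\lambda$-functional increases to zero, and the full curvature grows exponentially.
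\end{abstract}

\maketitle

\section{Introduction}

\noindent On a closed Riemannian manifold $(M^n,g)$, Perelman's functional $\lambda(g)$ is the lowest eigenvalue of $-4\Delta+R$. Modulo diffeomorphisms its gradient flow is the Ricci flow, and its critical points are the Ricci-flat metrics \cite{Per02}. More generally, the metrics with $\Ric=\Lambda g$ are the fixed points of
\begin{equation}\label{flow}
\partial_tg=-2\Ric_g+2\Lambda g .
\end{equation}
In DeTurck's gauge, the linearization of \eqref{flow} at a fixed point is $\partial_th=L_gh$, where
$$L_gh=\Delta h+2\mathring{R}h$$
is the Einstein operator on symmetric $2$-tensors. Our conventions are $\Delta=-\nabla^*\nabla$ and $\mathring Rg=\Ric$.

Dai and Wang \cite{DW18} extended $\lambda$ to spaces with isolated conical singularities, and showed that its critical points there are again Ricci-flat. One of their motivations is that such spaces arise from smooth ones, as limits and as singularities of the Ricci flow. It is then natural to ask which singular critical points the smooth flow actually reaches. For Einstein $4$-orbifolds this question was raised by Deruelle and Ozuch \cite{DO24}.

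We answer it for the basic non-orbifold singularity, the ordinary double point or \emph{node}
$$\cC=\{z\in\C^{m+1}\setminus\{0\}:\ z_0^2+\dots+z_m^2=0\},\qquad n=2m\geq6,$$
with its Ricci-flat K\"ahler cone metric. Let $Y$ be the small resolution of $\cC$ with the Candelas--de la Ossa metric if $m=3$, and the smoothing of $\cC$ with the Stenzel metric if $m\ge4$. This metric approaches the cone like $r^{-\beta}$, where
\begin{equation}\label{beta}
\beta=2\quad(m=3),\qquad \beta=\frac{2m}{m-1}\quad(m\geq4).
\end{equation}
A \emph{nodal Einstein space} is a compact Einstein space whose singularities are modeled on $\cC$, and a \emph{desingularization} replaces each node by a copy of $Y$ (see Definition \ref{def}). Our main result is the following.

\begin{thm}\label{main}
Let $(X^n,g_0)$, $n=2m\ge6$, be a nodal Einstein space with $\Ric_{g_0}=\Lambda g_0$, $\Lambda\in\R$, and with nodes $p_1,\dots,p_k$. For every sufficiently large $\mu$ there are a desingularization $M$ of $X$ and a smooth solution $g(t)$, $t\in[0,\infty)$, of \eqref{flow} on $M$ with the following properties as $t\to\infty$.
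\begin{enumerate}
\item $(M,g(t))$ converges to $(X,g_0)$ in the Gromov--Hausdorff sense, and in the smooth Cheeger--Gromov sense away from the nodes.
\item For each node $p_i$ there is an eigenvalue $\mu^{(i)}\in[\mu,2\mu]$ of the Friedrichs extension of $-L_{g_0}$ such that $e^{2\mu^{(i)}t/\beta}g(t)$, based at suitable points tending to $p_i$, converges to a rescaling of $Y$. Moreover $\sup_M|\Rm_{g(t)}|$ is comparable to $\max_ie^{2\mu^{(i)}t/\beta}$.
\item The Ricci curvature is uniformly bounded, and $\sup_M|R_{g(t)}-n\Lambda|\to0$ exponentially. In particular $\lambda(g(t))\to n\Lambda=\lambda(g_0)$.
\end{enumerate}
\end{thm}

Hein and Sun \cite{HS17} proved that the singular Calabi--Yau metric on a nodal hypersurface of degree $m+2$ in $\C P^{m+1}$, $m\ge3$, converges to $\cC$ at a polynomial rate at each node, in a holomorphic chart. Hence we obtain

\begin{cor}\label{CY}
Every nodal hypersurface of degree $m+2$ in $\C P^{m+1}$, $m\geq3$, with its Calabi--Yau metric, is the limit of an immortal solution of $\partial_tg=-2\Ric$ on a closed manifold $M$. If $m=3$, then $M$ is a small resolution of the quintic. If $m\ge4$, then $M$ is the smooth Calabi--Yau hypersurface of degree $m+2$. Along the flow the Ricci curvature and the diameter are bounded, the volume is bounded below, $\lambda(g(t))\nearrow0$, and $\sup|\Rm|$ grows exponentially.
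\end{cor}

\begin{remark}
By Cao's theorem \cite{Cao85}, the flow of any K\"ahler metric on a Calabi--Yau manifold converges smoothly. The corollary shows that this fails for Riemannian initial data, even if the flow is immortal, noncollapsed, and has bounded Ricci curvature.

Kotschwar, Munteanu and Wang \cite{KMW16} showed that under a Ricci curvature bound $|\Rm|$ grows at most exponentially in time. Taking products with flat tori, we see that exponential growth occurs on closed manifolds of every dimension $n\ge6$.
\end{remark}

The same proof produces ancient solutions from unstable modes. The space $E$ below is defined in \S2.

\begin{thm}\label{ancient}
Let $(X,g_0)$ be a nodal Einstein space. Suppose that $L_{g_0}\varphi=-\mu\varphi$ with $\mu<0$, and that $\varphi=r^{-\beta}c_i+O(r^{\kappa-\beta})$ at each node $p_i$, where $0\ne c_i\in E$ and $\kappa>0$. Then a desingularization of $X$ carries an ancient solution of \eqref{flow} which satisfies (1)--(3) as $t\to-\infty$, with all $\mu^{(i)}$ replaced by $\mu$.
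\end{thm}

For example, on the sine-cone over the link of $\cC$ one can take $\varphi=(\sin r)^{-\beta}e$ with $0\neq e\in E$ and $\mu=-\beta(n-1-\beta)$.

The closest earlier results concern orbifolds. Brendle and Kapouleas \cite{BK17} constructed an ancient flow out of a flat $4$-orbifold. Deruelle and Ozuch \cite{DO24} constructed ancient flows out of spherical $4$-orbifolds, and immortal flows converging to Einstein $4$-orbifolds whose self-dual curvature is negative. In \cite{DO24} the bubbles are driven by the curvature at the singular point, and this is the reason for the sign condition. Flows that keep a conical singularity were studied by Vertman \cite{Ver16} and Kr\"oncke--Vertman \cite{KV19} under a tangential stability condition, which fails for a node.

Our construction makes use of this failure. Eigentensors of $L_{g_0}$ may blow up like $r^{-\beta}$, which is exactly the rate at which $Y$ approaches its cone. So a decaying solution of the linearized flow on $X$ looks, near a node, like the exterior of a shrinking copy of $Y$. This way of matching an eigenmode to a stationary core goes back to Vel\'azquez \cite{Vel94}, and Stolarski \cite{Sto19} used it for finite-time singularities of doubly warped Ricci flows. Infinite-time conical degenerations of the Lagrangian mean curvature flow were constructed in \cite{STW24}.

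We proceed as follows. In \S3 we show that $r^{-\beta}$ is the most singular mode allowed on the cone, and we prove Liouville theorems on $\cC$ and $Y$. In \S4 we show that $-L_{g_0}$ has discrete spectrum, following the scheme of \cite{DW18} for $-4\Delta+R$, and that eigentensors with a nonzero singular term always exist. An approximate flow is built in \S5. The uniform linear estimate is proved in \S6 by a blow-up argument, a method used in \cite{BK17,DO24}. When $m=3$ the node is exactly at the threshold of Hardy's inequality, so the usual interval of good weights is empty. We therefore estimate a solution modulo a time-dependent Jacobi field, in the spirit of the excess decay argument of \cite{ES23}. The theorems are proved in \S7.

We do not claim that these flows are stable. Also, when $m=3$ and there are several nodes, the construction selects the small resolution and we cannot prescribe it.

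\section{Nodal Einstein spaces and their desingularizations}

\noindent The cone metric $g_\cC=dr^2+r^2g_N$ has K\"ahler form $\frac i2\partial\db r^2$, where $r^w$ is a constant multiple of $|z|$ and $w=\frac m{m-1}$. We write $h=O(r^p)$ if $|\nabla^jh|\le C_jr^{p-j}$ for all $j$. A tensor on $\cC$ is \emph{homogeneous of degree} $p$ if it equals $r^pe$ with $e$ parallel along the rays.

\emph{The case $m\ge4$.} Let $\Phi$ be $\sum dz_j^2$ divided by its pointwise norm, and set $E=\{{\rm Re}(c\Phi):c\in\C\}$. Write the points of $Y=\{\sum z_j^2=1\}$ as $\cosh\tau\,x+i\sinh\tau\,y$, with $x,y\in\R^{m+1}$ orthonormal. In the standard coframe $\varpi,\sigma_j,\tilde\sigma_j$ of the Stiefel manifold, the Stenzel metric \cite{Ste93,CGLP03} is
$$g_Y=F'(d\tau^2+\varpi^2)+F\coth\tau\sum\sigma_j^2+F\tanh\tau\sum\tilde\sigma_j^2,$$
where $F^m=\int_0^\tau\sinh^{m-1}(2x)\,dx$. We take for $r$ a suitable constant multiple of $e^{\tau/w}$, so that $e^{-2\tau}$ is a multiple of $r^{-\beta}$. Note that $r^2\sum(\sigma_j^2-\tilde\sigma_j^2)\in E$.

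\emph{The case $m=3$.} Here $g_N=\frac19\varpi^2+\frac16(g_1+g_2)$, where $g_1,g_2$ are the unit metrics on the factors of $S^2\times S^2$. Set $E=\R\,r^2(g_1-g_2)$. The metric on the small resolution \cite{CdO90,PT00} is
$$g_Y=\frac{r^2dr^2}{F}+\frac F9\varpi^2+\frac{r^2-1}6g_1+\frac{r^2+1}6g_2,\qquad F=r^2-\frac2{r^2+1}.$$

In both cases $g_Y$ is Ricci-flat K\"ahler, and the formulas give
$$g_Y=g_\cC+r^{-\beta}e_0+O(r^{-2\beta}),\qquad0\ne e_0\in E.$$
The isometries of $\cC$ act transitively on the unit sphere of $E$: use $z\mapsto e^{i\theta}z$ if $m\ge4$, and exchange the two spheres if $m=3$. Rescaling $Y$ and composing its chart at infinity with a similarity of $\cC$, we get for every $a\in E\setminus\{0\}$ a manifold $(Y_a,g_a)$ with
\begin{equation}\label{ga}
g_a=g_\cC+r^{-\beta}a+O(|a|^2r^{-2\beta})\quad\text{on }\{r\geq\varepsilon\},\qquad\varepsilon=|a|^{1/\beta}.
\end{equation}
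The norm on $E$ is scaled so that the chart covers this region. We let $\rho\ge\varepsilon$ be a smooth function on $Y_a$ which equals $r$ for $r\geq2\varepsilon$, obtained by scaling a fixed function on $Y$.

\begin{defn}\label{def}
A nodal Einstein space $(X,g_0)$ is a compact connected length space which is a smooth Einstein manifold $X_{\rm reg}$ outside finitely many points, each having a punctured neighborhood identified with $\{r<r_1\}\subset\cC$ so that $g_0=g_\cC+O(r^\kappa)$ for some $\kappa>0$. A desingularization of $X$ is a closed manifold obtained by replacing each of these neighborhoods by the corresponding part of some $Y_a$ with $|a|$ small.
\end{defn}

In a radially parallel frame,
$$L_\cC=\partial_r^2+\frac{n-1}r\partial_r-\frac1{r^2}T,\qquad T=\nabla^*\nabla-2\mathring R\ \text{ on } S^2T^*\cC|_N .$$
The \emph{indicial roots} are the numbers $p$ for which $p(p+n-2)$ is an eigenvalue of $T$. We use two standard facts from weighted elliptic theory \cite{LM85}.

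\smallskip
(W1) If $2-n<p<0$, every tensor $O(r^{p-2})$ on $Y$ is $\Delta$ of a unique tensor $O(r^p)$. The same holds for homogeneous tensors on $\cC$.

\smallskip
(W2) Consider an end $r\to0$ or $r\to\infty$ on which the metric is $g_\cC+O(r^{\kappa})$ or $g_\cC+O(r^{-\kappa})$ respectively. Suppose that $h=O(r^p)$ and $Lh=O(r^{q-2})$, where $r^q\ll r^p$. If the closed interval between $p$ and $q$ contains no indicial root, then $h=O(r^q)$. If it has length at most $\kappa$ and contains one root, in its interior, then $h$ differs by $O(r^q)$ from a solution of $L_\cC h=0$ belonging to that root. This solution may contain a factor $\log r$ only if the root is $1-m$. The bounds depend only on those of the data, and the same statements hold for $\Delta$.

\section{Spectrum of the Einstein operator on the model spaces}

\noindent On a Ricci-flat K\"ahler manifold, the Hermitian part of a symmetric tensor $h$ is a $(1,1)$-form $\alpha$, and its anti-Hermitian part is a $T^{1,0}$-valued $(0,1)$-form $\theta$. The operator $-L$ acts on them as the Hodge and Dolbeault Laplacians \cite[Chapter 12]{Bes87}. Thus, with $Dh=(d\alpha,d^*\alpha,\db\theta,\db^*\theta)$ and suitably normalized norms,
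\begin{equation}\label{weitz}
\int\langle-Lh,h\rangle=\int|Dh|^2\geq0
\end{equation}
for compactly supported $h$ on $\cC$ or $Y$.

\begin{lem}\label{dbar}
Let $\db\theta=0$ and $\db^*\theta=0$. Suppose either that $\theta=O(r^{-p})$ on $Y$ with $p>\beta$, or that $m=3$ and $\theta$ is homogeneous of degree $-p=-2$ on $\cC$. Then $\theta=0$.
\end{lem}
\begin{proof}
We may assume $p<\beta+\frac12$. The $(0,1)$-forms $\theta_j=dz_j(\theta)$ are $\db$-closed and of order $r^{w-1-p}$. By (W1) we can solve $\db^*\db v_j=\db^*\theta_j$ with $v_j$ of order $r^{w-p}$. Then $\theta_j-\db v_j$ is harmonic, so it vanishes by (W1).

Since $\sum z_jdz_j=0$, the function $f=\sum z_jv_j$ is holomorphic. It has order $r^{2w-p}$. If $m\ge4$, then $2w=\beta$, so $f$ decays and is zero. If $m=3$, then $f$ is a holomorphic function on the normal variety $\cC\cup\{0\}$ which vanishes at $0$. It grows more slowly than $|z|$, because $2w-p\leq1<w$. So again $f=0$.

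Therefore $V=(v_0,\dots,v_m)$ is a tangent vector field of order $r^{1-p}$ with $\db V=\theta$. On the small resolution $V$ is at first defined only off the exceptional curve. Locally it differs from a smooth solution by a holomorphic field, so it extends by Hartogs' theorem. Finally $\db^*\db V=0$, and (W1) gives $V=0$.
\end{proof}

\begin{prop}\label{conespec}
The lowest eigenvalue of $T$ is $-\Theta$, where $\Theta=\beta(n-2-\beta)$, and its eigenspace is $E$. The tensors $r^{-\beta}e$, $e\in E$, are trace-free and divergence-free.
\end{prop}

For $m=3$ this borderline eigenvalue is known in the physics literature, see \cite{GHP03}.

\begin{proof}
\emph{Case 1: $m=3$.} By \eqref{weitz} and the sharpness of Hardy's inequality, $T\geq-4=-\Theta$. Suppose $Te=-4e$, and let $h=r^{-2}e$. Let $\zeta$ be a standard cutoff equal to $1$ on $\{1\leq r\leq R\}$ and supported in $\{\frac12\le r\le2R\}$. Since $Lh=0$,
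$$\int|D(\zeta h)|^2=\int|\nabla\zeta|^2|h|^2\leq C.$$
The integral of $|Dh|^2$ over $\{1\le r\le R\}$ is a multiple of $\log R$, so $Dh=0$. By Lemma \ref{dbar}, $\theta=0$.

The form $\alpha$ is dilation invariant, so $\alpha=\alpha_2+d\log r\wedge\alpha_1$ with $\alpha_1,\alpha_2$ forms on $N\cong S^2\times S^3$. As $\alpha$ is closed and coclosed, $\alpha_1$ is harmonic, hence zero, and then $\alpha_2$ is harmonic. So the eigenspace has dimension at most one. Conversely, $g_1-g_2$ corresponds to the difference of the two area forms. This is a closed primitive $(1,1)$-form, and hence coclosed.

\emph{Case 2: $m\ge4$.} Call horizontal the orthogonal complement of $\partial_r$ and $J\partial_r$. The group $O(m+1)$ acts transitively on $N$, and each stabilizer contains an element acting as $-1$ on the horizontal space. So the invariant $1$-form ${\rm div}(r^{-\beta}\Phi)$ is a combination of $dr$ and $Jdr$ with radial coefficients. It also has weight $2$ under $z\mapsto e^{i\theta}z$, so it vanishes. Since $\Phi$ is trace-free, the leading term of $\Ric_{g_a}=0$ reads $L_\cC(r^{-\beta}a)=0$. Thus $T=-\Theta$ on $E$. Note that
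$$\Theta=4m-\beta^2\geq\tfrac{80}9,\qquad2<\beta\leq\tfrac83.$$

The curvature of $\cC$ at $r=1$ is horizontal. It equals the curvature of the quadric of complex dimension $d=m-1$ with Einstein constant $2m$, minus the tensor of constant holomorphic sectional curvature $4$. In a horizontal unitary frame in which $\Phi_{ik}=\delta_{ik}/\sqrt d$, this is
$$R_{i\bar jk\bar l}=(\beta-2)(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj})-\beta\,\delta_{ik}\delta_{jl}.$$
On Hermitian tensors the eigenvalues of $\mathring R$ are therefore $0$, $-2$ and $2\beta-2$. There $T\geq-(4\beta-4)\ge-\frac{20}3>-\Theta$.

Identify anti-Hermitian tensors with symmetric tensors of type $(2,0)$, and write $h=u\Phi+h'$ with $h'\perp\Phi$ pointwise. Here $(\mathring Rh)_{ik}=-R_{i\bar jk\bar l}h_{jl}$, so
\begin{equation}\label{pot}
\langle-2\mathring Rh,h\rangle\geq-(4m-4\beta+8)|u|^2 .
\end{equation}
Let $Z$ be a horizontal unit vector. The purely horizontal part of $\nabla_Z\Phi$ vanishes, by the stabilizer element above. Its other components are computed from $\nabla_Z\partial_r=Z$, which gives $\nabla_Z\Phi\perp\Phi$ and $|\nabla_Z\Phi|^2=2/d$. Summing over $2d$ directions, the horizontal differential of $u$ satisfies
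\begin{equation}\label{dH}
|d_Hu|\leq|\nabla h|+2|h'|.
\end{equation}

Now let $h\neq0$ be $L^2$-orthogonal to $\Phi$, so that $\int_Nu=0$. Then $\|d_Hu\|^2\geq2m\|u\|^2$. Indeed, decompose $u$ according to its weights $q\in w\mathbb Z$ under $J\partial_r$. For $q=0$ the inequality is Lichnerowicz's estimate on the K\"ahler--Einstein quadric. For $q\neq0$ the Bochner--Kodaira identity gives the lower bound $2d|q|\geq2m$. By \eqref{dH} and Cauchy--Schwarz,
$$2m\|u\|^2\leq\Big(1+\frac4\Theta\Big)\big(\|\nabla h\|^2+\Theta\|h'\|^2\big).$$
Together with \eqref{pot}, this gives
$$\langle(T+\Theta)h,h\rangle\geq\Big(\frac{2m\Theta}{\Theta+4}-(\beta-2)^2-4\Big)\|u\|^2\geq\Big(\frac{160}{29}-\frac{40}9\Big)\|u\|^2 .$$
This is positive if $u\ne0$. If $u=0$, the left side is at least $\Theta\|h'\|^2>0$.
\end{proof}

Thus $-\beta$ is the smallest indicial root which is at least $1-m$, and $-\beta=1-m$ exactly when $m=3$. The indicial roots of $\Delta$ on $1$-forms avoid $(2-n,0]$, since $\cC$ has no parallel $1$-form. From now on we take $\kappa\in(0,1)$ so small that $L_\cC$ has no indicial root in $(-\beta,\kappa-\beta]$, and $\Delta$ on $1$-forms has none in $(2-n,\kappa]$.

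Let $Bh={\rm div}\,h-\frac12d\,{\rm tr}\,h$. On an Einstein manifold,
\begin{equation}\label{comm}
\begin{gathered}
B(\mathcal L_Vg)=(\Delta+\Lambda)V,\qquad BL=(\Delta+\Lambda)B,\\
L(\mathcal L_Vg)=\mathcal L_{(\Delta+\Lambda)V}g,
\end{gathered}
\end{equation}
and the linearization of $-2\Ric+2\Lambda g$ is $Lh-\mathcal L_{Bh}g$.

\begin{prop}\label{jacobi}
For each $e\in E$ there is a unique tensor $S_ae$ on $Y_a$ with
$$L(S_ae)=0,\qquad S_ae=r^{-\beta}e+O(\varepsilon|e|r^{-\beta-1}).$$
It is trace-free. Every solution of $Lh=0$ on $Y_a$ with $h=O(r^{\kappa-\beta})$ is of this form.
\end{prop}
\begin{proof}
By scaling we work on $Y$. Differentiating \eqref{ga} in $a$ gives a solution $h_0=r^{-\beta}e+O(r^{-2\beta})$ of the linearized Ricci-flat equation, namely a Lie derivative of $g_Y$ plus a multiple of $g_Y$. By Proposition \ref{conespec}, $Bh_0=O(r^{-2\beta-1})$. Solve $\Delta V=-Bh_0$ with $V=O(r^{-\beta})$, and put $Se=h_0+\mathcal L_Vg_Y$. Then $B(Se)=0$, so $L(Se)=0$. The trace of $Se$ is a decaying harmonic function, hence zero.

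Let $Lh=0$ and $h=O(r^{\kappa-\beta})$. By (W2), $h=r^{-\beta}(e+e'\log r)+O(r^{-p})$ with $p>\beta$, where $e'=0$ unless $m=3$. If $m=3$, Green's formula for $h$ and $Se'$ gives $e'=0$ as well. Subtracting $Se$, it remains to prove that $h=O(r^{-p})$ implies $h=0$.

There is no indicial root strictly between $\beta+2-n$ and $-\beta$, so we may take $p>m-1$. Then \eqref{weitz} applies to $h$, and $Dh=0$. By Lemma \ref{dbar}, $\theta=0$. For $\alpha$ we may now assume $2<p<3$. Integrating from infinity and using $H^2_c(Y;\R)=H_{n-2}(Y;\R)=0$, we write $\alpha=d\xi$ with $\xi=O(r^{1-p})$. By (W1) we may arrange $d^*\xi=0$. Then $\xi$ is harmonic and decays, so $\xi=0$.
\end{proof}

\begin{lem}\label{liouville}
Let $\partial_th=Lh$ on $Z\times(-\infty,0]$, where $Z=Y$, or $Z=\cC$ and $\rho=r$. If $|h|\leq C\rho^{-\beta}(1+\rho^2+|t|)^{\kappa/2}$, then $h$ does not depend on $t$.
\end{lem}
\begin{proof}
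On $Y$ we argue as in \cite{CM21}. Let $P_R=\{\rho\le R\}\times[-R^2,0]$, and let $\zeta$ be a cutoff equal to $1$ on $P_R$ and supported in $P_{2R}$. By interior estimates, $f=(\partial_t-L)(\zeta h)$ satisfies $\|f\|_{L^2}\le CR^{-2}\|h\|_{L^2(P_{4R})}$. Multiplying by $\partial_t(\zeta h)$ and using \eqref{weitz}, we get
$$\|\partial_th\|_{L^2(P_R)}\leq CR^{-2}\|h\|_{L^2(P_{4R})}.$$
Iterating and letting $R\to\infty$, we see that $h$ is a polynomial in $t$. It is constant because $\kappa<2$.

On $\cC$, consider the component of $h$ along an eigenvector of $T$, and write it as $r^pv$, where $p\geq-\beta$ is the larger indicial root. Then $v$ solves the radial heat equation in dimension $d=n+2p\geq2$. As $r\to0$ we have $|v|\le Cr^{-\beta-p}$, which is $o(r^{2-d})$ if $d>2$ and bounded if $d=2$. By the maximum principle, $v$ is obtained from its values at time $-R^2$ by the radial heat kernel. At a fixed $(r,t)$ and for large $R$, the time derivative of this kernel is at most $CR^{-d-2}e^{-cy^2/R^2}$ with respect to the measure $y^{d-1}dy$. Hence $|\partial_tv|\leq CR^{\kappa-2-\beta-p}\to0$.
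\end{proof}

\section{Spectrum and eigentensors on a nodal Einstein space}

\noindent In this section $L=L_{g_0}$, and $r$ is extended to a positive function on $X_{\rm reg}$.

\begin{thm}\label{spec}
The operator $-L$ with domain $C_0^\infty(X_{\rm reg})$ is bounded below, and its Friedrichs extension has compact resolvent. At a node $p_i$ every eigentensor satisfies
\begin{equation}\label{exp}
\varphi=r^{-\beta}c_i(\varphi)+O(r^{\kappa-\beta}),\qquad c_i(\varphi)\in E.
\end{equation}
\end{thm}
\begin{proof}
Let $h$ be compactly supported in $\{r<1\}\subset\cC$, and put $v=r^{m-1}h$. Then
$$Q_\cC(h):=\int\langle-L_\cC h,h\rangle=\int_0^1\!\!\int_N\Big(|\partial_rv|^2+\frac{\langle(T+(m-1)^2)v,v\rangle}{r^2}\Big)r\,dr,$$
and $T+(m-1)^2\geq0$. For $p>0$, Hardy's inequality gives $\int r^{p-1}|v|^2dr\le C_p\int|\partial_rv|^2r\,dr$. Hence
\begin{equation}\label{hardy}
\int r^p\big(|\nabla h|^2+r^{-2}|h|^2\big)\leq C_p\,Q_\cC(h)\qquad\text{for every }p>0 .
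\end{equation}
The quadratic form of $g_0$ differs from $Q_\cC$ by at most $C\int r^\kappa(|\nabla h|^2+r^{-2}|h|^2)$. By \eqref{hardy} with $p=\kappa/2$, this is at most $\frac12Q_\cC(h)$ if $h$ is supported close to the node. A partition of unity now shows that $-L$ is bounded below, and that near a node its form norm is equivalent to that of $Q_\cC$. By \eqref{hardy} with $p=1$ and Rellich's lemma, the form domain embeds compactly in $L^2$.

By \eqref{hardy} and interior estimates, an eigentensor is $O(r^{1-m-p})$ for every $p>0$. Applying (W2) finitely many times, we get $\varphi=r^{-\beta}(c+c'\log r)+O(r^q)$ with $q>-\beta$. The logarithm can occur only if $m=3$, and then it is excluded by $\int|\partial_rv|^2r\,dr<\infty$. Applying (W2) to $\varphi-r^{-\beta}c$ gives \eqref{exp}.
\end{proof}

We write $\varphi_j$ for an orthonormal basis of eigentensors, with $-L\varphi_j=\mu_j\varphi_j$.

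\begin{lem}\label{ode}
If $\partial_th=Lh$ on $X_{\rm reg}$ and $|h|\le Cr^{-\beta}$ locally uniformly in $t$, then $e^{\mu_jt}\langle h(t),\varphi_j\rangle_{L^2}$ is constant.
\end{lem}
\begin{proof}
Test the equation against $\zeta_l\varphi_j$. Here $\zeta_l=\zeta(x/l)$, $x=\log r$, and $\zeta$ rises from $0$ to $1$ on $[-2,-1]$. By \eqref{exp},
$$[L,\zeta_l]\varphi_j=r^{-\beta-2}\big(\partial_x^2\zeta_l+(n-2-2\beta)\partial_x\zeta_l\big)c_i(\varphi_j)+O(r^{\kappa-\beta-2}),$$
with support in $\{-2l\le x\le-l\}$. If $2\beta<n-2$, then $\int r^{-\beta}|[L,\zeta_l]\varphi_j|$ is exponentially small in $l$. If $2\beta=n-2$, it is $O(1/l)$. Now let $l\to\infty$.
\end{proof}

The next proposition is the reason why Theorem \ref{main} needs no hypothesis on $X$.

\begin{prop}\label{window}
Let $\sigma>0$. If $\mu$ is large, then for each node $p_i$ there is an eigentensor $\varphi$ with eigenvalue in $[\mu,(1+\sigma)\mu]$ and $c_i(\varphi)\neq0$.
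\end{prop}
\begin{proof}
Suppose that this fails at $p_i$ along a sequence $\mu\to\infty$. Let $H_\mu$ and $H$ be the Friedrichs extensions of $-L$ on $(X,\mu g_0)$ and on $\cC$. In rescaled coordinates at $p_i$ we have $\mu g_0=g_\cC+O(\mu^{-\kappa/2}r^\kappa)$.

Fix $\psi\in C^\infty_0(\cC)$. For nonreal $z$, the tensors $(H_\mu-z)^{-1}\psi$ are bounded in $L^2$, and near the vertex in the norm of $Q_\cC$. So any weak limit lies in the form domain of $H$ and solves the limiting equation. It therefore equals $(H-z)^{-1}\psi$. Consequently $h_\mu=F(H_\mu)\psi$ converges weakly to $F(H)\psi$ for each $F\in C_0^\infty(\R)$.

Take $F\ge0$ nonzero and supported in $(1,1+\sigma)$. Then $h_\mu$ is a finite sum of eigentensors with $c_i=0$, and $\|H_\mu^jh_\mu\|_{L^2}\le C_j$ for all $j$. The argument for \eqref{exp}, applied to all the tensors $H_\mu^jh_\mu$ together, gives $|h_\mu|\le Cr^{\kappa-\beta}$ on $\{r\le1\}$ with $C$ independent of $\mu$. Hence $r^\beta F(H)\psi\to0$ at the vertex.

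Now take $\psi=r^{-\beta}v(r)e$ with $0\ne e\in E$. On such tensors $H$ acts as the radial Laplacian in dimension $d=n-2\beta$. So $r^\beta F(H)\psi$ tends at the vertex to a positive multiple of
$$e\int_0^\infty F(\xi^2)\hat v(\xi)\,\xi^{d-1}d\xi,$$
where $\hat v$ is the Hankel transform. If $v\geq0$ is nonzero and supported close to $0$, then $\hat v>0$ on $[0,1+\sigma]$. This is a contradiction.
\end{proof}

\begin{lem}\label{gauge}
Let $L\varphi=-\mu\varphi$ with $\mu\neq0$, and suppose that \eqref{exp} holds at every node. Then there is a tensor with the same properties and the same coefficients $c_i$ which is annihilated by $B$.
\end{lem}
\begin{proof}
By \eqref{comm}, $V=B\varphi=O(r^{-\beta-1})$ satisfies $(\Delta+\Lambda)V=-\mu V$. Since $\beta+1<n-2$, (W2) gives $V=O(r^\kappa)$. So $\mathcal L_Vg_0=O(r^{\kappa-2})=O(r^{\kappa-\beta})$. By \eqref{comm}, the tensor $\varphi+\mu^{-1}\mathcal L_Vg_0$ is as required.
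\end{proof}

\section{The approximate solution}

\noindent Given $\mu\neq0$, set
\begin{equation}\label{const}
\delta=\frac\kappa{40\beta},\qquad\sigma=\frac{\delta}{\beta+\kappa/2},\qquad\eta=e^{-\mu t},\qquad s=\eta^{1/(\beta+\kappa/2)} .
\end{equation}
We work on the half-line $I_*=\{t:\eta(t)\leq\eta_*\}$, where $\eta_*$ is small and will be decreased several times. Constants may depend on $\mu$, but not on $\eta_*$.

For Theorem \ref{main}, let $\mu$ be as in Proposition \ref{window}. Let $u$ be a generic linear combination of the tensors $e^{-\mu_jt}\varphi_j$ with $\mu_j\in[\mu,(1+\sigma)\mu]$. For Theorem \ref{ancient}, let $u=e^{-\mu t}\varphi$. In both cases we modify the summands by Lemma \ref{gauge}. Then $\partial_tu=Lu$ and $Bu=0$, so $u$ solves the linearization of \eqref{flow}. Near $p_i$,
\begin{equation}\label{u}
u=r^{-\beta}a_i(t)+O(\eta r^{\kappa-\beta}),
\end{equation}
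and this expansion may be differentiated in $t$. Each $a_i$ is an $E$-valued sum of exponentials, not identically zero. So $e^{\mu^{(i)}t}a_i(t)$ has a nonzero limit for one of the exponents $\mu^{(i)}$, and all time derivatives of $a_i$ are $O(|a_i|)$.

We drop the index $i$ and put $\varepsilon=|a|^{1/\beta}$. By \eqref{const}, $c\,\eta s^\delta\le\varepsilon^\beta\le C\eta$. Therefore
\begin{equation}\label{scales}
cs^2\leq\varepsilon\leq Cs^{1+20\delta},\qquad\eta\rho^{-\beta}\leq Cs^{-3\delta}\rho^\delta\quad\text{for }\rho\geq\varepsilon .
\end{equation}

Let $\chi$ be a smooth function of $r/s$ which is $0$ for $r\le s$ and $1$ for $r\geq2s$. Glue $Y_{a(t)}$ into each node, and define
$$G=(1-\chi)g_a+\chi(g_0+u),\qquad K=-\tfrac12\big((1-\chi)S_a\dot a+\chi\,\partial_tu\big).$$
The metric $G$ is our approximate flow, and $K$ approximates $\Ric_G-\Lambda G$. The function $\rho$ is extended by $r$ to the whole glued manifold.

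We identify the glued manifolds at different times as follows. The chart of $Y_{a(t)}$ is that of a fixed $Y$ composed with a similarity of $\cC$ whose logarithmic derivative is bounded, with all its derivatives. So the time vector fields of $Y\times I_*$ and of $X\times I_*$ differ by a field of size $O(\rho)$. We use the first on $\{\rho\le2\varepsilon\}$ and the second on $\{\rho\geq4\varepsilon\}$, and interpolate between them. The flow of the resulting field $\partial_t$ identifies all the time slices with one desingularization $M$.

From now on $O(\cdot)$ includes the corresponding bounds for derivatives with respect to $\rho\nabla$ and $\rho^2\partial_t$. We have $\partial_t\rho=O(\rho)$, $\partial_tg_a=O(1)$ and $\partial_t(S_ae)=O(\rho^{-\beta})$ for fixed $e$. Since $\eta^2s^{-2\beta}=s^\kappa$, \eqref{ga} and \eqref{u} give, on a fixed neighborhood of each node,
\begin{equation}\label{near}
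G-g_a=O(\rho^\kappa),\qquad(\partial_t-L_G)(S_ae)=O(|e|\rho^{\kappa-\beta-2}).
\end{equation}

\begin{lem}\label{error}
Let $k_G=\Ric_G-\Lambda G$. The three tensors
$$\partial_tG+2k_G,\qquad k_G-K,\qquad(\partial_t-L_G)K$$
are $O(\eta s^{10\delta}\rho^{\delta-\beta-2})$. Moreover $K=O(\min\{1,\eta\rho^{-\beta}\})$, ${\rm tr}_GK=O(s^{\kappa/2})$, and $k_G=O(s^{6\delta}\rho^{\delta-2})$.
\end{lem}
\begin{proof}
Note that $\kappa/2\ge40\delta$. On $\{\rho\leq2s\}$ the asserted bound for the three tensors is at least $cs^{\kappa/2+11\delta-2}$.

On $\{\rho\le s\}$ we have $\Ric_G=0$ and $L_GK=0$, and all three tensors are $O(1)$.

On $\{s\le\rho\le2s\}$ we have $G=g_a+O(s^\kappa)$. By Proposition \ref{jacobi} and \eqref{scales}, also $K=-\frac12S_a\dot a+O(s^{\kappa/2+20\delta})$. So the three tensors are $O(s^{\kappa/2+20\delta-2})$ there.

On $\{\rho\geq2s\}$, both $u$ and $\partial_tu$ solve the linearized equation. So the three tensors are quadratically small, of size
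$$\eta^2\rho^{-2\beta-2}\le\eta s^{\kappa/2-\delta}\rho^{\delta-\beta-2}.$$

Finally, $K$ is trace-free and $O(\varepsilon^\beta\rho^{-\beta})$ on $\{\rho\le s\}$, and it is $O(\eta\rho^{-\beta})=O(s^{\kappa/2})$ on $\{\rho\geq s\}$. The bound for $k_G$ follows from those for $K$ and $k_G-K$, by \eqref{scales}.
\end{proof}

\section{Weighted estimates for the linearized flow}

\noindent For $\gamma\ge0$, define $\nu$ by $e^{-\nu t}=\eta s^\gamma$. Let $I=[t_1,t_2]\subset I_*$. Write $|h|_j(x,t)$ for the scale-invariant parabolic $C^{j,1/2}$ norm of $h$ on the backward cylinder of radius $c\rho$ at $(x,t)$, intersected with $M\times I$. For a small fixed $c$ these cylinders have uniformly bounded geometry after rescaling. Set
$$\|h\|_{\cX_\gamma}=\sup_{M\times I}e^{\nu t}\rho^{\beta}|h|_2,\qquad\|f\|_{\cY_\gamma}=\sup_{M\times I}e^{\nu t}\rho^{\beta+2-\delta}|f|_0 .$$
We regard compact subsets of $X_{\rm reg}$ as subsets of $M$.

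\begin{prop}\label{inner}
Given $\gamma$ and a compact set $\Omega_0\subset X_{\rm reg}$, there are a compact set $\Omega_0\subset\Omega\subset X_{\rm reg}$ and constants $C,\eta_*$ with the following property. If $I\subset I_*$, $(\partial_t-L_G)h=f$, and $h(t_1)$ is supported in $\Omega_0$, then
$$\|h\|_{\cX_\gamma}\leq C\Big(\|f\|_{\cY_\gamma}+\sup_{\Omega\times I}e^{\nu t}|h|+e^{\nu t_1}\|h(t_1)\|_{C^{2,1/2}}\Big).$$
\end{prop}
\begin{proof}
Fix a node, and a neighborhood $U=\{\rho\le r_0\}$ of it which is disjoint from $\Omega_0$. On $U$ we extend $h$ and $f$ by zero to $t<t_1$. Write
$$h=S_{a(t)}b(t)+h^\perp,\qquad b(t)\in E,$$
where $h^\perp(t)$ is orthogonal to $S_{a(t)}E$ in $L^2(\{\rho\le2\varepsilon\})$. By unique continuation this determines $b(t)$. Put
$$\mathcal N=\sup_{U\times I}e^{\nu t}\rho^{\beta-\delta}|h^\perp|+\sup_{t\in I,\ t-1\le t'\le t}\frac{e^{\nu t}|b(t)-b(t')|}{(t-t'+\varepsilon(t)^2)^{\delta/2}} .$$
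Evaluating the decomposition at a fixed radius $r\le r_0$ gives, for $\varepsilon\ll r$,
\begin{equation}\label{b}
e^{\nu t}|b(t)|\leq Cr^\delta\mathcal N+Cr^\beta e^{\nu t}\sup_{\{\rho=r\}}|h(t)| .
\end{equation}
We claim that $\mathcal N\le C(\|f\|_{\cY_\gamma}+\sup_{\Omega\times I}e^{\nu t}|h|)$ for suitable $\Omega,C,\eta_*$. With \eqref{b}, this bounds $e^{\nu t}\rho^\beta|h|$, and the proposition follows from the Schauder estimates.

Suppose the claim is false. Then there is a sequence of solutions, with $\eta_*\to0$, for which $\mathcal N=1$, $\|f\|_{\cY_\gamma}\to0$, and $\sup_{\Omega\times I}e^{\nu t}|h|\to0$ for every compact $\Omega$. As $r$ is arbitrary in \eqref{b}, $e^{\nu t}|b|\to0$ uniformly. One of the two expressions in $\mathcal N$ exceeds $\frac14$ somewhere:
\begin{itemize}
\item[(a)] either the first, at $(x_0,t_0)$, and we put $\ell=\rho(x_0,t_0)$;
\item[(b)] or the second, at $(t_0,t')$, and we put $\ell^2=t_0-t'+\varepsilon(t_0)^2$.
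\end{itemize}
In both cases $\ell\geq\varepsilon(t_0)$ and $\ell\to0$. Consider
$$\tilde h=e^{\nu t_0}\ell^{\beta-\delta}\big(h-S_{a(t)}b(t_0)\big).$$
Rescale parabolically by $\ell$ about $t_0$, keeping the pointwise norm of $\tilde h$ unchanged. By \eqref{near}, a subsequence of the rescaled metrics converges to a static limit $Z$. This limit is $\cC$ if $\varepsilon(t_0)/\ell\to0$, and a rescaling of $Y$ otherwise. In the new variables, $\mathcal N=1$ implies
$$|\tilde h|\leq C\rho^{-\beta}(\rho^2+|t|)^{\delta/2}.$$
By \eqref{near} and the smallness of $f$, $(\partial_t-L)\tilde h\to0$ locally uniformly. So a subsequence of $\tilde h$ converges locally uniformly to an ancient solution $h_\infty$ on $Z$. By Lemma \ref{liouville}, it is independent of time.

At time $0$ the tensor $\tilde h$ is a rescaling of $h^\perp$, so $|h_\infty|\le\rho^{\delta-\beta}$. If $Z=\cC$, then $h_\infty=0$ by separation of variables, because $\delta-\beta$ is not an indicial root. If $Z\neq\cC$, then $h_\infty\in SE$ by Proposition \ref{jacobi}, and the orthogonality condition gives $h_\infty=0$.

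In case (a) this is a contradiction, since $|h_\infty|\ge\frac14$ at a point where $\rho=1$. In case (b), $e^{\nu t_0}\ell^{-\delta}(b(t')-b(t_0))$ subconverges to some $e\neq0$. As $h_\infty=0$, the rescaled tensors $h^\perp(t')$ converge to $-r^{-\beta}e$ if $Z=\cC$, and to $-Se$ otherwise. The first violates the bound $Cr^{\delta-\beta}$ as $r\to0$. The second violates the orthogonality condition.
\end{proof}

Now fix $\gamma\in(9\delta,10\delta)$ such that $\nu$ is not one of the $\mu_j$. Let $\Pi$ be the orthogonal projection of $L^2(X)$ onto the span of the finitely many $\varphi_j$ with $\mu_j<\nu$. Approximate these $\varphi_j$ in $L^2$ by tensors in $C_0^\infty(X_{\rm reg})$, and let $\Psi$ be the span of the approximations. If they are close enough, then for $h\ne0$,
\begin{equation}\label{cones}
\begin{aligned}
h\in\Psi&\ \Longrightarrow\ \|\Pi h\|>\|h-\Pi h\|,\\
h\perp\Psi&\ \Longrightarrow\ \|\Pi h\|<\|h-\Pi h\|.
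\end{aligned}
\end{equation}
Orthogonality to $\Psi$ always refers to $g_0$.

\begin{prop}\label{linear}
If $\eta_*$ is small, then for every $I=[t_1,t_2]\subset I_*$ and every $f\in\cY_\gamma$ the problem
$$(\partial_t-L_G)h=f,\qquad h(t_1)\in\Psi,\qquad h(t_2)\perp\Psi$$
has a unique solution. It satisfies $\|h\|_{\cX_\gamma}\le C\|f\|_{\cY_\gamma}$, with $C$ independent of $I$.
\end{prop}
\begin{proof}
The problem is a square linear system for $h(t_1)\in\Psi$, so it suffices to prove the estimate. If it fails, there is a sequence with $\eta_*\to0$, $\|h\|_{\cX_\gamma}=1$ and $\|f\|_{\cY_\gamma}\to0$. All norms on $\Psi$ are equivalent, so Proposition \ref{inner} gives times $t_0$ with $e^{\nu t_0}\sup_\Omega|h(t_0)|\geq c>0$.

A subsequence of $e^{\nu t_0}h(t_0+\cdot)$ converges to a solution $h_\infty\not\equiv0$ of $\partial_th=L_{g_0}h$ on $X_{\rm reg}\times J$, where $J$ is a closed interval, possibly unbounded or a point. It satisfies $|h_\infty|\le e^{-\nu t}r^{-\beta}$, and the corresponding boundary condition at each finite endpoint of $J$. The functions
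$$x(t)=e^{\nu t}\|\Pi h_\infty\|,\qquad y(t)=e^{\nu t}\|h_\infty-\Pi h_\infty\|$$
are bounded. By Lemma \ref{ode}, $h_\infty(t)\neq0$ for all $t\in J$, and for some $c>0$ the function $e^{-ct}x$ is nondecreasing and $e^{ct}y$ is nonincreasing.

If $J$ is unbounded below, then $y\equiv0$. Otherwise $x>y$ at the left endpoint, by \eqref{cones}. In both cases $x>y$ on $J$. The same reasoning at the right end gives $x<y$ on $J$, a contradiction.
\end{proof}

\section{Ricci flow and the $\lambda$-functional on the desingularization}

\noindent We now prove Theorems \ref{main} and \ref{ancient} together.

\emph{Existence.} Let $V(g)$ be the DeTurck vector field of $g$ with respect to $G(t)$. For $g=G+h$, the equation
\begin{equation}\label{deturck}
\partial_tg=-2\Ric_g+2\Lambda g+\mathcal L_{V(g)}g
\end{equation}
takes the form
\begin{equation}\label{fixed}
(\partial_t-L_G)h=-(\partial_tG+2k_G)-k_G\circ h-h\circ k_G+Q(h).
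\end{equation}
Here $Q(h)=h*\nabla^2h+\nabla h*\nabla h+\Rm_G*h*h$, with coefficients that are smooth functions of $h$.

By \eqref{scales} and $\gamma>9\delta$, every $h$ in the unit ball of $\cX_\gamma$ satisfies
\begin{equation}\label{small}
|h|_2\leq Cs^{6\delta}\rho^\delta .
\end{equation}
By this and the last bound in Lemma \ref{error}, the right side of \eqref{fixed} is a Lipschitz map from this ball to $\cY_\gamma$, with constant $C\sup_{I}s^{6\delta}$. Its value at $h=0$ has norm at most $C\sup_Is^{10\delta-\gamma}$. Both quantities tend to zero with $\eta_*$.

Proposition \ref{linear} and the contraction principle therefore give a solution with $\|h\|_{\cX_\gamma}\le1$ on every compact interval $I\subset I_*$. Exhausting $I_*$ and passing to a limit, we obtain a solution on $I_*$ with the same bound. It is smooth in the interior of $I_*$ by parabolic regularity. Pulling $g$ back by the flow of $-V(g)$ and translating time, we get a solution of \eqref{flow} on $M$. It is immortal if $\mu>0$ and ancient if $\mu<0$.

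\emph{Properties (1) and (2).} These hold for $G(t)$ by construction, since $\varepsilon_ie^{\mu^{(i)}t/\beta}$ has a positive limit and $|\Rm_G|\le C\rho^{-2}$. By \eqref{small} and interior estimates, they hold for $g(t)$.

\emph{Property (3).} Under \eqref{deturck}, the tensor $k=\Ric_g-\Lambda g$ satisfies
$$\partial_tk=L_gk-2k\circ k+\mathcal L_{V(g)}k .$$
We write this as $(\partial_t-L_G)k=Pk$, where $P=(L_g-L_G)+\mathcal L_{V(g)}-(k\circ\cdot+\cdot\circ k)$. By \eqref{small} and Lemma \ref{error}, for every tensor $q$,
\begin{equation}\label{P}
|Pq|_0\leq Cs^{6\delta}\rho^{\delta-2}|q|_2 .
\end{equation}
Since $K\in\cX_0$, Lemma \ref{error} and \eqref{P} show that $k'=k-K$ satisfies
$$(\partial_t-L_G)k'=Pk'+f,\qquad\|f\|_{\cY_{6\delta}}\leq C .$$
We also have the weak bound $\|k'\|_{\cY_{6\delta}}\le C$. Indeed, $k_G-K$ is covered by Lemma \ref{error}, while $|k-k_G|_0\le C\eta s^\gamma\rho^{-\beta-2}$ and $\rho\geq cs^2$.

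Let $[t_1,t_2]$ lie in the interior of $I_*$, and let $\zeta(t)$ rise from $0$ to $1$ on $[t_1,t_1+1]$. Apply Proposition \ref{inner}, with $6\delta$ in place of $\gamma$, to $\zeta k'$. The weak bound controls both $\dot\zeta k'$ and the supremum over $\Omega$. By \eqref{P}, the term $P(\zeta k')$ is absorbed into the left side when $\eta_*$ is small. Hence $\|\zeta k'\|_{\cX_{6\delta}}\leq C$, uniformly in $t_1$ and $t_2$. After shrinking $I_*$ once more, \eqref{scales} gives
$$|\Ric_g-\Lambda g-K|\leq C\eta s^{6\delta}\rho^{-\beta}\leq Cs^{3\delta}.$$
Since $K$ is bounded, so is $\Ric_g$. Since ${\rm tr}_GK=O(s^{\kappa/2})$, we get $|R_g-n\Lambda|\le Cs^{3\delta}$. Finally $\min R_g\le\lambda(g)\le\max R_g$, so $\lambda(g(t))\to n\Lambda$. This is $\lambda(g_0)$, because $R_{g_0}=n\Lambda$ and the constant functions lie in the Friedrichs domain of the Laplacian of $X$. The proofs of Theorems \ref{main} and \ref{ancient} are complete. \qed

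\smallskip
Corollary \ref{CY} is the case $\Lambda=0$ of Theorem \ref{main}. For $m\geq4$, replacing each node by its Milnor fibre $Y$ produces the smooth hypersurface of the same degree. The monotonicity of $\lambda(g(t))$ is Perelman's.

\end{document}
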